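\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\out}{\mathrm{out}}

\title{Optimal Size--Depth Tradeoffs for Monotone Reachability\\ via Oblivious Shortcuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
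\maketitle

\begin{abstract}
The \emph{parallel reachability} problem asks whether $s$--$t$ reachability in an $m$-edge directed graph can be decided with $m^{1+o(1)}$ work and $m^{o(1)}$ depth. Known barriers concern particular ways of adding edges to the graph. The most general one, for Steiner shortcuts, gives depth $n^{1/56-o(1)}$ \cite{BFH26}.

This paper settles the problem for monotone circuits that read the graph as their input. We give layered DAGs with $m$ edges on which every monotone circuit of depth $D$ for $s$--$t$ reachability, even a randomized one, has size
\[
\tOm\left(m^2/D+m^3/D^5\right),
\]
and we give matching circuits for all layered DAGs. Thus almost-linear size forces depth $m^{1-o(1)}$, and subpolynomial depth forces size $m^{3-o(1)}$, although a sequential circuit of size $O(m)$ exists. The proof converts an arbitrary monotone circuit into a fixed schedule of ordinary shortcutting steps.

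We also strengthen the barriers for shortcuts chosen with full knowledge of the graph. For shortcut sets with almost-linearly many edges, we raise the diameter lower bound from $n^{2/9}$ to $n^{1/4-o(1)}$. For certified shortcut sets, we raise it from $n^{1/4}$ to $n^{1/3-o(1)}$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

There are two classical ways to decide whether a vertex $s$ reaches a vertex $t$ in a directed graph with $n$ vertices and $m$ edges. Graph search has linear work but may need linear depth. Repeated squaring has polylogarithmic depth but pays for the whole transitive closure. The difficulty of getting both guarantees at once is called the \emph{transitive closure bottleneck} \cite{KK93}. With almost-linear work, depth $n^{1/2+o(1)}$ is achievable \cite{Fin20,JLS19}, and denser graphs admit smaller depth \cite{ABGS26}. These algorithms add a \emph{shortcut set}, that is, a set of edges from the transitive closure. The aim is to reduce the \emph{diameter}, the largest finite distance.

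\paragraph{Barriers for shortcuts.}
Hesse \cite{Hes03} proved that $O(m)$ shortcuts may leave polynomial diameter. Later work \cite{HP21,LWWX22,VXX24,HXX25} raised the bound to $\Omega(n^{2/9})$. These arguments break if new \emph{Steiner} vertices may be added \cite{BFG25}. Bernstein, Fleischmann, Haeupler, Hoppenworth, and Saranurak \cite{BFH26} recently obtained a polynomial barrier in that setting, and deduced a circuit lower bound.

\begin{theorem}[Adapted from \cite{BFH26}]\label{thm:prior}
For an infinite family of DAGs, the following holds for all $\eps>0$. A monotone circuit with $O(m^{1+\eps})$ wires that maps each set of vertices to the set reachable from it has depth at least $n^{1/56-O(\eps)}$.
\end{theorem}

\paragraph{Reading the graph as input.}
In Theorem~\ref{thm:prior} the graph is fixed and the circuit has $n$ outputs. We study the decision problem itself. A \emph{host} is a directed graph $G=(V,E)$ with two terminals $s,t$. The function $\Reach_G:\{0,1\}^E\to\{0,1\}$ tells whether a given subgraph contains a directed $s$--$t$ path.

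A \emph{monotone circuit} is built from variables, constants, and AND and OR gates of fan-in two. Its size is its number of nodes.\footnote{Allowing unbounded fan-in and counting wires, as in \cite{BFH26}, changes our bounds by logarithmic factors only. Throughout, $\tOm$ and $\widetilde O$ hide polylogarithmic factors, and $\log$ has base two.} A \emph{randomized} circuit of size $S$ and depth $D$ is a distribution over circuits within these bounds that is correct on each input with probability at least $2/3$.

For a DAG with $m$ edges, both classical algorithms are monotone circuits. A sweep in topological order has size $O(m)$, and repeated squaring has size $\widetilde O(m^3)$ and depth $O(\log^2 m)$. Karchmer and Wigderson \cite{KW90} showed that this depth is optimal. Known size--depth tradeoffs for connectivity and iterated matrix products \cite{COST16,Ros24,DR26} concern formulas or depth that is at most logarithmic. Strong tradeoffs at larger depth are known for other monotone functions \cite{RM99,dRFJ25,GMRS25}. This leaves the following question.

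\begin{question}\label{q:main}
Does reachability in DAGs have monotone circuits of size $m^{1+o(1)}$ and depth $m^{0.99}$? Does it have monotone circuits of size $m^{2.99}$ and depth $m^{o(1)}$?
\end{question}

\subsection{Our Main Contribution: The Monotone Size--Depth Tradeoff}

Both answers are negative. In fact we determine the whole tradeoff for \emph{layered} DAGs, in which every edge goes from one layer to the next.

\begin{theorem}\label{thm:main}
Let $m$ be sufficiently large.
\begin{enumerate}[label=(\alph*)]
\item There is a layered DAG $G$ with at most $m$ edges such that, for every integer $1\le D\le m$, every randomized monotone circuit of depth $D$ for $\Reach_G$ has size
\[
\tOm\left(\frac{m^2}{D}+\frac{m^3}{D^5}\right).
\]
\item For every layered DAG $G$ with $m$ edges and every integer $1\le D\le m$, the function $\Reach_G$ has a deterministic monotone circuit of depth $O(D\log m+\log^2m)$ and size $O(m^2/D+m^3/D^5)$.
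\end{enumerate}
\end{theorem}

\paragraph{Implications.}
A monotone circuit of size $m^{1+\eps}$ needs depth $\tOm(m^{1-\eps})$, so a work-efficient circuit is essentially as sequential as graph search. A monotone circuit of depth $m^{o(1)}$ needs size $m^{3-o(1)}$, so deciding one pair at low depth is essentially as expensive as computing the transitive closure. Both exponents are optimal over all DAGs. It also follows that no work-efficient algorithm with depth $n^{1-\Omega(1)}$, including those of \cite{Fin20,JLS19}, can be implemented by monotone circuits.

\paragraph{Open questions.}
Theorem~\ref{thm:main} does not apply to circuits with negations or to general parallel algorithms. It concerns a different function from Theorem~\ref{thm:prior}, and we do not improve the exponent for Steiner shortcuts of a fixed graph. We also leave open the exact tradeoff at intermediate depths for DAGs that are not layered.

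\subsection{Other Contributions}

\paragraph{Shortcut sets with almost-linearly many edges.}
For shortcut sets with $O(n)$ edges, the best known diameter lower bound is $\Omega(n^{1/4})$ \cite{BH23,VXX24}. An algorithm can afford $O(m)$ edges, and there the best bound was $\Omega(n^{2/9})$ \cite{HXX25}. We remove this gap in the exponent.

\begin{theorem}\label{thm:shortcut}
There is an infinite family of layered DAGs with in- and out-degrees at most two such that, for every $\kappa\ge1$, adding $\kappa n$ shortcuts leaves diameter $\Omega\bigl(n^{1/4}/(\kappa^3\log^7n)\bigr)$. In particular, $m^{1+\eps}$ shortcuts leave diameter $\tOm(n^{1/4-3\eps})$.
\end{theorem}

To find out whether Steiner vertices help in the worst case, \cite{BFH26} asks for almost-linear Steiner shortcuts of diameter $o(n^{2/9})$. By Theorem~\ref{thm:shortcut}, any exponent below $1/4$ would suffice.

\paragraph{Certified shortcut sets.}
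A shortcut set $H$ is \emph{certified} if for every $(u,w)\in H$ there is a vertex $v$ with $(u,v),(v,w)\in E\cup H$. Haeupler, Roeyskoe, and Zhang \cite{HRZ26} introduced this notion and showed that it captures the known near-linear-time constructions. They proved a diameter lower bound of $\tOm(n^{1/4})$ for certified sets of size $\widetilde O(m)$. We reach exponent $1/3$, which is the exponent Kogan and Parter \cite{KP22} achieve without certification.

\begin{theorem}\label{thm:certified}
For every $\eps>0$, there is an infinite family of DAGs in which every certified shortcut set with $O(m^{1+\eps})$ edges leaves diameter $n^{1/3-O(\eps)}$.
\end{theorem}

\paragraph{Dynamic programs and arithmetic depth reduction.}
The lower bound of Theorem~\ref{thm:main} carries over to $(\min,+)$ circuits for approximate shortest paths and to monotone arithmetic circuits. Valiant, Skyum, Berkowitz, and Rackoff \cite{VSBR83} reduce an arithmetic circuit of size $S$ and degree $d$ to polylogarithmic depth and size $S^3d^{O(1)}$. We show that no depth reduction that preserves monotonicity can lower the exponent $3$. See Section~\ref{sec:semiring}.

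\subsection{Our Techniques}

The proof of Theorem~\ref{thm:prior} builds special graphs in which every Steiner vertex can be replaced by an original vertex. We prove a replacement theorem that applies to every host and to arbitrary gates. Replace each vertex of the host by polylogarithmically many copies, and take any small monotone circuit for the resulting graph. We extract a \emph{schedule} for the original host: a fixed list of steps of the form ``if $u,v$ and $v,w$ are known to be connected, connect $u,w$.'' The number of steps is linear in the circuit size, and the number of rounds is nearly linear in the depth. Schedules are a non-adaptive form of the certified shortcuts of \cite{HRZ26}, and are related to Eppstein's non-adaptive relaxation sequences \cite{Epp23}.

To extract the schedule, we evaluate the circuit on random cuts. After a small set of cuts is discarded, each gate has few minimal reasons to accept. We then keep one random copy of each vertex. The reasons that survive at a typical gate involve only $O(1)$ vertices, and the gate can be simulated by taking a transitive closure on those vertices.

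The ingredients have a long history. Discarding cuts is Razborov's approximation method \cite{Raz85}, with the closure operation of Rossman \cite{Ros14}; see also \cite{GMR13,ALWZ21}. Choosing one copy of each vertex is the index gadget of lifting theorems \cite{RM99,GGKS20,LMM22,dRV25}. Those theorems typically turn proof \emph{width} into circuit size. Here we need to count individual steps, and we need one schedule that serves many inputs.

Schedules are much easier to analyze. In a graph of width $W$ that mixes rapidly, a step with two distant vertices lies on a random path with probability at most $W^{-2}$. With three mutually distant vertices, the probability is at most $W^{-3}$. We show that depth far below the path length needs many steps of the first kind, and depth far below its square root needs many of the second kind. This gives the two terms in Theorem~\ref{thm:main}.

Theorems~\ref{thm:shortcut} and~\ref{thm:certified} have short, independent proofs. The idea behind Theorem~\ref{thm:shortcut} is to use edge vectors of many lengths in one graph, with longer vectors appearing in fewer layers.

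\section{From Monotone Circuits to Shortcuts}\label{sec:template}

In this section we prove the replacement theorem. Vertices other than $s$ and $t$ are called \emph{inner}.

\subsection{Oblivious shortcut schedules}

\begin{definition}[Schedules]
A \emph{step} is a triple $(u,v,w)$ of distinct vertices. A \emph{schedule} is a sequence of rounds, each of which is a set of steps. It runs on an $s$--$t$ path $P$ as follows. Initially the \emph{known} pairs are the edges of $P$, regarded as unordered pairs. If a round contains $(u,v,w)$, and $\{u,v\}$ and $\{v,w\}$ are known when the round starts, then $\{u,w\}$ is known when it ends. Known pairs stay known. The schedule \emph{solves} $P$ if $\{s,t\}$ is known at the end.
\end{definition}

A step that appears in several rounds is counted once for each. The \emph{blow-up} $G^{(b)}$ of a host $G$ has $b$ copies of each inner vertex and one copy of each terminal. For each edge $(u,v)$ of $G$, it has an edge from every copy of $u$ to every copy of $v$.

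\begin{theorem}[Replacement Theorem]\label{thm:template}
There are absolute constants $c_0,c_1$ with the following property. Let $G$ be a host with $n$ vertices, and let $\pi$ be a distribution on its directed $s$--$t$ paths. Let $N,b$ be positive integers with $b\ge c_0\log^3N$ and $bn\le N$. Suppose that $\Reach_{G^{(b)}}$ has a randomized monotone circuit of size $S\le N$ and depth $D$. Then there is a schedule on $V(G)$ such that:
\begin{enumerate}
\item it has at most $c_1S$ steps and at most $(D+1)\lceil\log n\rceil$ rounds, and
\item it solves a path drawn from $\pi$ with probability at least $1/6$.
\end{enumerate}
\end{theorem}

\paragraph{Useful notation.}
A \emph{coloring} assigns $0$ or $1$ to each vertex, with $s$ colored $0$ and $t$ colored $1$. Let $\mu$ be the uniform measure on colorings of $G^{(b)}$. For a coloring $\chi$, let $M_\chi$ be the subgraph of monochromatic edges. It has no $s$--$t$ path.

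A \emph{transversal} $U$ contains one copy of each vertex of $G$. For a path $P$ of $G$, let $P^U$ be its copy on $U$, regarded as an input with no other edges. Draw $P$ from $\pi$, and draw $U$ and $\chi$ uniformly and independently. By averaging, some circuit $C$ in the support of the randomized circuit has $\Pr[C(P^U)=1]-\Pr[C(M_\chi)=1]\ge1/3$. Fix this circuit, and delete nodes that do not lead to its output. Then
\begin{equation}\label{eq:advantage}
\Pr[C(P^U)=1]\ge\frac13
\qquad\text{and}\qquad
\Pr[C(M_\chi)=1]\le\frac23.
\end{equation}
For a node $g$ of $C$, let $A_g$ be the set of colorings $\chi$ with $g(M_\chi)=1$. Set
\[
k:=\lceil\log N\rceil,\qquad \eta:=(3N)^{-2k-2},\qquad R:=16k\ln(1/\eta).
\]
Since $R=O(\log^3N)$, we can choose $c_0$ so that $b\ge54R$.

A \emph{literal} is a pair consisting of an inner vertex of $G^{(b)}$ and a color. A \emph{term} $\tau$ is a set of literals on distinct vertices. Those vertices form its \emph{support}, and $|\tau|$ is its \emph{width}. We write $[\tau]$ for the set of colorings that satisfy $\tau$.

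\subsection{How to localize the gates}

\paragraph{Discarding a few colorings.}
Start with $\calE=\varnothing$. While there are a node $g$ and a term $\tau$ of width at most $2k$ with
\[
0<\mu\bigl([\tau]\setminus(A_g\cup\calE)\bigr)\le\eta,
\]
add $[\tau]\setminus(A_g\cup\calE)$ to $\calE$. Each pair $(g,\tau)$ is used at most once, and there are at most $N(3N)^{2k}$ pairs. Hence the final set satisfies $\mu(\calE)<1/3$.

A \emph{certificate} of $g$ is a term $\tau$ of width at most $2k$ with $[\tau]\subseteq A_g\cup\calE$. It is \emph{minimal} if no proper subset is a certificate of $g$. Because the process has stopped,
\begin{equation}\label{eq:closed}
|\tau|\le2k\ \text{ and }\ \mu\bigl([\tau]\setminus(A_g\cup\calE)\bigr)\le\eta
\quad\Longrightarrow\quad \tau\text{ is a certificate of }g.
\end{equation}
To count minimal certificates we use a standard robust sunflower estimate, whose proof we include.

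\begin{lemma}\label{lem:spread}
Let $\calF$ be a nonempty family of terms of width $j$, where $1\le j\le2k$. Suppose that every nonempty term $\alpha$ is contained in at most $R^{-|\alpha|}|\calF|$ members of $\calF$. Then a uniform coloring satisfies some member of $\calF$ with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
First select each literal independently with probability $1/2$. Let
\[
\nu:=2^{-j}|\calF|,\qquad \Delta:=\sum_{\tau\cap\tau'\ne\varnothing}2^{-|\tau\cup\tau'|},
\]
where the sum is over ordered pairs from $\calF$, including equal pairs. Janson's inequality \cite[Theorem 2.14]{JLR00} states that the probability that no member is fully selected is at most $\exp(-\nu^2/(2\Delta))$. Grouping pairs by $\alpha=\tau\cap\tau'$ gives
\[
\Delta\le\sum_{\tau\in\calF}\ \sum_{\varnothing\ne\alpha\subseteq\tau}R^{-|\alpha|}|\calF|\,2^{|\alpha|-2j}
=\nu^2\bigl((1+2/R)^j-1\bigr)\le\frac{8k\nu^2}{R}.
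\]
So the failure probability is at most $\exp(-R/(16k))=\eta$.

A uniform coloring instead selects exactly one literal at each vertex. Pass from the first experiment to the second one vertex $v$ at a time, conditioning on all other vertices. Each term has at most one literal at $v$. So either success is already certain, or it is equivalent to selecting some literal from a fixed set of zero, one, or two literals at $v$. These events have probabilities $0,1/2,3/4$ before the change and $0,1/2,1$ after it. The success probability therefore never decreases.
\end{proof}

\begin{lemma}\label{lem:count}
For every node $g$, term $\sigma$, and integer $j\ge0$, at most $R^j$ minimal certificates of $g$ contain $\sigma$ and have width $|\sigma|+j$.
\end{lemma}
\begin{proof}
We use induction on $j$, for all $\sigma$ at once. The case $j=0$ is trivial. Suppose the bound fails for some $j\ge1$. Then $|\sigma|+j\le2k$. Let $\calF$ consist of the terms $\tau\setminus\sigma$ for the certificates $\tau$ being counted, so that $|\calF|>R^j$.

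If a nonempty term $\alpha$ lies in some member of $\calF$, the induction hypothesis for $\sigma\cup\alpha$ shows that it lies in at most $R^{j-|\alpha|}<R^{-|\alpha|}|\calF|$ members. Hence Lemma~\ref{lem:spread} applies. The members of $\calF$ avoid the support of $\sigma$, so all but an $\eta$ fraction of $[\sigma]$ satisfies a certificate of $g$. By \eqref{eq:closed}, $\sigma$ is itself a certificate. This contradicts minimality.
\end{proof}

\paragraph{Keeping one copy of each vertex.}
A term \emph{survives} if its support lies in the transversal $U$. Let $I_g$ be the union of the supports of the surviving minimal certificates of $g$, and let $V_g:=I_g\cup\{s,t\}$. Define the \emph{bag} $B_g\subseteq U$ as follows.
\begin{itemize}
\item If $g$ is a gate with inputs $h,h'$, then $B_g:=V_g\cup V_h\cup V_{h'}$.
\item If $g$ is the variable of an edge $(u,v)$ with $u,v\in U$, then $B_g:=V_g\cup\{u,v\}$.
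\item For every other node, $B_g:=V_g$.
\end{itemize}

\begin{lemma}\label{lem:transversal}
For a sufficiently large absolute constant $c_1$, some transversal $U$ has the following properties.
\begin{enumerate}[label=(U\arabic*)]
\item Every surviving minimal certificate of every node has width at most $k$.\label{U:narrow}
\item No certificate of the output node survives.\label{U:out}
\item $\sum_g|B_g|^4\le c_1S$.\label{U:bags}
\item $\Pr_{P\sim\pi}[C(P^U)=1]\ge1/6$.\label{U:accept}
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $U$ uniformly. It contains any given $j$ inner vertices with probability at most $b^{-j}$. By Lemma~\ref{lem:count} with $\sigma=\varnothing$, a node has at most $(R/b)^j\le54^{-j}$ surviving minimal certificates of width $j$ in expectation. So \ref{U:narrow} fails with probability at most $N\sum_{j>k}54^{-j}\le1/53$.

By \eqref{eq:advantage}, $\mu(A_\out\cup\calE)<1$, so the empty term is not a certificate of the output. Every surviving certificate contains a surviving minimal one. Thus \ref{U:out} fails with probability at most $\sum_{j\ge1}54^{-j}=1/53$.

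For \ref{U:bags}, fix $g$. We count the tuples $(\tau_1,\dots,\tau_4)$ of minimal certificates of $g$ whose supports cover exactly $j$ vertices in total. Let $j_i$ be the number of vertices first covered by $\tau_i$. There are at most $(j+1)^3$ choices of $(j_1,\dots,j_4)$. Given $\tau_1,\dots,\tau_{i-1}$, the restriction $\sigma$ of $\tau_i$ to the vertices already covered has at most $3^j$ possibilities, and only one when $i=1$. Given $\sigma$, Lemma~\ref{lem:count} leaves at most $R^{j_i}$ choices of $\tau_i$. So there are at most $(j+1)^3(27R)^j$ tuples.

Each tuple survives with probability at most $b^{-j}$, and every $4$-tuple of vertices of $I_g$ is covered by a surviving tuple. Therefore
\[
\mathbb E\,|I_g|^4\le\sum_{j\ge1}j^4(j+1)^3(27R/b)^j\le\sum_{j\ge1}j^4(j+1)^32^{-j}=O(1).
\]
A bag is a union of at most three sets $I_h$ and at most four further vertices. Hence $\mathbb E\sum_g|B_g|^4=O(S)$. For large $c_1$, Markov's inequality shows that \ref{U:bags} fails with probability at most $1/10$.

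The three failure probabilities sum to less than $1/6$. By \eqref{eq:advantage}, with probability at least $1/6$ over $(U,P)$, properties \ref{U:narrow}--\ref{U:bags} hold and $C(P^U)=1$. Averaging over $U$ gives \ref{U:accept}.
\end{proof}

Fix this transversal and identify it with $V(G)$. For a coloring $\chi$ of $V(G)$, let $f_g(\chi)=1$ if $\chi$ satisfies a surviving certificate of $g$, and let $f_g(\chi)=0$ otherwise. These functions are local stand-ins for the nodes of the circuit.

\begin{claim}\label{cla:local}
The function $f_g$ depends only on the colors of $V_g$, and $f_\out$ is identically zero. Moreover:
\begin{enumerate}[label=(\roman*)]
\item If $g=h\vee h'$, then $f_g\ge f_h\vee f_{h'}$.
\item If $g=h\wedge h'$, then $f_g\ge f_h\wedge f_{h'}$.
\item If $g$ is the variable of an edge $(u,v)$ inside $U$ and $\chi(u)=\chi(v)$, then $f_g(\chi)=1$.
\item If $g$ is the constant $1$, then $f_g$ is identically one.
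\end{enumerate}
\end{claim}
\begin{proof}
The definition of $f_g$ is unchanged if we use only minimal certificates, so $f_g$ depends only on $V_g$. Property \ref{U:out} gives $f_\out=0$.

For (i), a certificate of $h$ or $h'$ is a certificate of $g$. For (ii), suppose $\chi$ satisfies surviving minimal certificates $\tau$ of $h$ and $\tau'$ of $h'$. Then $\tau\cup\tau'$ is a term, and it has width at most $2k$ by \ref{U:narrow}. Also
\[
[\tau\cup\tau']\subseteq(A_h\cup\calE)\cap(A_{h'}\cup\calE)=A_g\cup\calE.
\]
For (iii), the restriction of $\chi$ to the inner vertices among $u,v$ forces the edge to be monochromatic, so it is a certificate. For (iv), the empty term is a certificate.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:template}}

The \emph{height} of a node is the length of the longest circuit path ending at it. Our schedule has phases $0,\dots,D$, each with $\lceil\log n\rceil$ rounds. For each node $g$ of height $i$, put all steps with three vertices in $B_g$ into each of the first $\lceil\log|B_g|\rceil$ rounds of phase $i$. By \ref{U:bags}, there are at most $c_1S$ steps.

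Run this schedule on a path $P$. Let $\calK_i$ be the graph of known pairs after phase $i$, and let $\calK_{-1}$ consist of the edges of $P$. The steps for a node $g$ of height $i$ perform repeated squaring on its bag. Thus
\begin{equation}\label{eq:clique}
\text{every connected component of }\calK_{i-1}[B_g]\text{ is a clique in }\calK_i.
\end{equation}

\begin{claim}\label{cla:simulate}
Let $g$ have height $i$, and suppose $g(P^U)=1$. If a coloring $\chi$ makes every edge of $\calK_i[V_g]$ monochromatic, then $f_g(\chi)=1$.
\end{claim}
\begin{proof}
We use induction on $i$. By \eqref{eq:clique}, each component of $\calK_{i-1}[B_g]$ meets $V_g$ in a set on which $\chi$ is constant. So we can recolor vertices outside $V_g$ to get a coloring $\chi'$ that is constant on each component. The terminals keep their colors because they lie in $V_g$. Since $f_g(\chi)=f_g(\chi')$, it suffices to show that $f_g(\chi')=1$.

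If $g$ is a constant, this is Claim~\ref{cla:local}(iv). If $g$ is a variable, its edge lies on $P$ and hence in $\calK_{-1}[B_g]$, so Claim~\ref{cla:local}(iii) applies. Finally, let $g$ be a gate, and let $h$ be an input of $g$ with $h(P^U)=1$. Then $h$ has some height $i'<i$, and $\calK_{i'}[V_h]$ is a subgraph of $\calK_{i-1}[B_g]$. By induction, $f_h(\chi')=1$. This holds for at least one input of an OR gate and for both inputs of an AND gate. Claim~\ref{cla:local}(i) and (ii) give $f_g(\chi')=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:template}]
By \ref{U:out}, we have $V_\out=\{s,t\}$. Suppose $C(P^U)=1$ but $\{s,t\}$ never becomes known. Then every coloring meets the hypothesis of Claim~\ref{cla:simulate} at the output, which contradicts $f_\out=0$. So the schedule solves every path $P$ with $C(P^U)=1$. By \ref{U:accept}, these paths have probability at least $1/6$.
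\end{proof}

\section{The Size--Depth Tradeoff}\label{sec:tradeoff}

We now prove Theorem~\ref{thm:main}. By Theorem~\ref{thm:template}, part (a) reduces to finding a distribution on paths that is hard for schedules.

\subsection{Lower bounds for schedules}

\paragraph{The construction.}
Let $a,L\ge1$ be integers, and let $W:=2^a$. The host $H_{L,W}$ is a layered de Bruijn graph. Its inner vertices are the pairs $(i,z)$ with $i\in[L]$ and $z\in\{0,1\}^a$. For $i<L$, the vertex $(i,z_1\cdots z_a)$ has edges to $(i+1,z_2\cdots z_a0)$ and $(i+1,z_2\cdots z_a1)$. We also add edges from $s$ to all of layer $1$, and from all of layer $L$ to $t$. There are $2WL$ edges.

A uniform $s$--$t$ path is given by a uniform bit string $y_1\cdots y_{L+a-1}$. Its vertex in layer $i$ has label $y_i\cdots y_{i+a-1}$. Call two inner vertices \emph{far} if their layers differ by at least $a$.\begin{lemma}\label{lem:schedule}
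Let $q\in\{2,3\}$, let $r\ge1$ be an integer, and suppose $L\ge8ar^{q-1}$. If a schedule with at most $r$ rounds solves a uniform path of $H_{L,W}$ with probability at least $1/6$, then its number of steps is
\[
T\ge\frac{LW^q}{36\,a\,r^{q-2}}.
\]
\end{lemma}
\begin{proof}
Put $\lambda:=ar^{q-2}$. A step is \emph{wide} if it contains $q$ pairwise far inner vertices. Let $X$ be the number of wide steps whose three vertices lie on the random path $P$. Pairwise far layers read disjoint bits of the string, so $\mathbb E X\le T/W^q$. We will show that $P$ is not solved if $X\le L/(6\lambda)$. Markov's inequality then gives $1/6\le6\lambda T/(LW^q)$, as required.

Fix a path $P$ with $X\le L/(6\lambda)$, and \emph{mark} the inner vertices of these $X$ steps. Whenever two consecutive marked vertices are at most $\lambda$ edges apart on $P$, give the edges between them length zero. Give all other edges length one, and let $d$ be the resulting distance along $P$. At most $3X\lambda\le L/2$ edges have length zero, so $d(s,t)>L/2$. The distance between consecutive marked vertices is either zero or greater than $\lambda$. Hence
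\begin{equation}\label{eq:marked}
u,v\text{ marked and }d(u,v)\le\lambda\quad\Longrightarrow\quad d(u,v)=0.
\end{equation}

All known pairs lie on $P$. Let $p_j:=1+j\lambda$ and $\lambda_j:=a(j+1)^{q-2}$. We claim that after $j\le r$ rounds, every known pair has one of three types:
\begin{itemize}
\item \emph{left}: both vertices are within distance $p_j$ of $s$;
\item \emph{right}: both vertices are within distance $p_j$ of $t$;
\item \emph{short}: both vertices are inner, and their distance is at most $\lambda_j$.
\end{itemize}
Since $2p_r\le4r\lambda\le L/2<d(s,t)$, a left pair and a right pair share no vertex. For the same reason, $\{s,t\}$ has none of these types. So the claim implies the lemma.

The claim holds for $j=0$, and a pair keeps its type as $j$ grows. Suppose that a step $(u,v,w)$ in round $j+1\le r$ derives $\{u,w\}$ from $\{u,v\}$ and $\{v,w\}$. Note that $\lambda_j\le\lambda$.

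\textbf{Case 1: one of the two pairs is left or right.} By symmetry, say it is left. The other pair is then left or short. All three vertices are within distance $p_j+\lambda_j\le p_{j+1}$ of $s$, so the new pair is left.

\textbf{Case 2: both pairs are short, and the step is wide.} All three vertices are marked. By \eqref{eq:marked}, $d(u,v)=d(v,w)=0$, so the new pair is short.

\textbf{Case 3: both pairs are short, and the step is not wide.} If $q=2$, then $u$ and $w$ are not far, so $d(u,w)<a=\lambda_{j+1}$. If $q=3$, then some two of the three vertices are at distance less than $a$. Whichever two they are, $d(u,w)\le\lambda_j+a=\lambda_{j+1}$. The new pair is again short.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}\label{sec:finish}

\paragraph{Choosing the parameters.}
We first build a host for a single depth $D\ge1$. Choose $q=2$ if $m^2/D\ge m^3/D^5$, and $q=3$ otherwise. Set
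\[
N:=m^3,\quad b:=\lceil c_0\log^3N\rceil,\quad \ell:=\lceil\log m\rceil,\quad r:=(D+1)\ell,\quad L:=8\ell r^{q-1}.
\]

Suppose that $4Lb^2\le m$. Let $W=2^a\ge2$ be the largest power of two with $2WLb^2\le m$. Then $W\ge m/(4Lb^2)$ and $a\le\ell$. The host $H_{L,W}^{(b)}$ is layered and has at most $m$ edges, and $b\,|V(H_{L,W})|\le m$.

Consider a randomized circuit of size $S$ and depth $D$ for this host. We may assume $S\le N$. Theorem~\ref{thm:template} and Lemma~\ref{lem:schedule} give
\[
c_1S\ge\frac{LW^q}{36\,\ell\,r^{q-2}}
=\tOm\left(\frac{m^q}{L^{q-1}r^{q-2}}\right)
=\begin{cases}\tOm(m^2/D)&\text{if }q=2,\\ \tOm(m^3/D^5)&\text{if }q=3.\end{cases}
\]

If instead $4Lb^2>m$, then $D^{q-1}=\tOm(m)$, and it suffices to prove a bound of $\Omega(m)$. Take the host to be a path with $m$ edges, whose reachability function is the AND of $m$ variables. A randomized circuit must contain each variable with probability at least $1/3$, so its size is at least $m/3$.

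\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply this construction for each $D=1,2,4,\dots,2^{\lceil\log m\rceil}$, with a budget of $\lfloor m/(\lceil\log m\rceil+1)\rfloor$ edges each. Join the hosts in series, identifying the terminal $t$ of each with the terminal $s$ of the next. The result $G$ is layered and has at most $m$ edges.

Given a circuit of depth $D$ for $\Reach_G$, round $D$ up to a power of two. Set all variables outside the corresponding host to $1$. This yields a circuit for that host, and the bound follows.
\end{proof}

\paragraph{Matching circuits.}
The upper bound combines short searches with matrix products.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We may assume that $s$ reaches $t$. Delete all vertices that lie on no $s$--$t$ path. At most $m+1$ vertices remain, and the first and last layers are $\{s\}$ and $\{t\}$. Some residue class of layers modulo $D$ has at most $(m+1)/D$ vertices. Let $Z_0,\dots,Z_p$ be these layers together with the first and last. Call their vertices \emph{hubs}. There are $h=O(m/D)$ hubs.

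In parallel for all $i$, compute the Boolean reachability matrix $M_i$ from $Z_{i-1}$ to $Z_i$, using a separate layer-by-layer sweep from each hub. This takes size $O(hm)=O(m^2/D)$ and depth $O(D\log m)$. The answer is the $1\times1$ matrix $M_1\cdots M_p$.

Give $M_i$ weight $|Z_{i-1}|+|Z_i|$, so the total weight is at most $2h$. Greedily split the sequence into consecutive groups, each of which is a single matrix or has weight at most $2h/D$. Any two consecutive groups have combined weight greater than $2h/D$, so there are $O(D)$ groups.

Multiply the matrices in each group along a balanced binary tree. Each triple of hubs in a group appears in at most one of these products. The total size is therefore $O(D(h/D)^3)=O(m^3/D^5)$, and the depth is $O(\log^2m)$. Finally, multiply the group products from left to right. Since $|Z_0|=1$, these are vector--matrix products, of total size $O(h^2)$ and depth $O(D\log m)$.
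\end{proof}

\section{Extensions to Other Circuits and to Shortcut Sets}

We first transfer the main lower bound to two other circuit models. We then turn to shortcuts that may depend on the input graph.

\subsection{Extension to Dynamic Programs and Arithmetic Circuits}\label{sec:semiring}

\begin{corollary}\label{cor:semiring}
For the graph $G$ of Theorem~\ref{thm:main}(a), the same size--depth lower bound holds for the following circuits with nonnegative constants:
\begin{enumerate}
\item $(\min,+)$ circuits that approximate the $s$--$t$ distance within any finite factor, for all nonnegative edge weights;
\item $(+,\times)$ circuits that compute $\sum_P\prod_{e\in P}x_e$, where $P$ ranges over the $s$--$t$ paths.
\end{enumerate}
\end{corollary}
\begin{proof}
On nonnegative reals, the map $y\mapsto[y=0]$ turns $\min$ into OR and $+$ into AND. Using edge weights $1-x_e$, a circuit of the first kind becomes a monotone circuit for $\Reach_G$. The map $y\mapsto[y>0]$ does the same for a circuit of the second kind.
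\end{proof}

For any polylogarithmic $D$, the host built for that depth in Section~\ref{sec:finish} has polylogarithmically many layers. Its path polynomial has polylogarithmic degree and a monotone circuit of size $O(m)$. By the same proof, it needs size $\tOm(m^3)$ at depth $D$. This is the claimed optimality of the exponent in \cite{VSBR83}.

\subsection{Shortcut Sets with Almost-Linearly Many Edges}

As in \cite{BH23,VXX24,HXX25}, each layer of our graph offers a binary choice, and a critical path makes the choices that maximize a linear function. The new feature is the spacing of the edge vectors. It makes a typical subpath of length $g$ one of about $g^{4/3}$ possibilities, while coordinates still grow almost linearly.

\paragraph{The construction.}
For $j\ge0$, let $\Gamma_j$ list the vectors $(q,0,p)$ and $(0,q,p)$ for all integers $1\le q\le2^j$ and $0\le p\le q$. Then $|\Gamma_j|\le4^{j+1}$. Let $J\ge2$, $L:=2^J$, and $X:=JL$.

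Define vectors $\bc_1,\dots,\bc_L$ as follows: as $i$ runs through the odd multiples of $2^j$, let $\bc_i$ run cyclically through $\Gamma_j$. This sequence has two properties.
\begin{enumerate}[label=(S\arabic*)]
\item Each coordinate of $\sum_i\bc_i$ is at most $L(J/2+1)\le X$. Indeed, each $j<J$ contributes $L/2^{j+1}$ vectors with entries at most $2^j$, and $j=J$ contributes one vector.\label{S:sum}
\item Any $8^{j+1}$ consecutive vectors include all of $\Gamma_j$.\label{S:window}
\end{enumerate}
The graph $G$ has vertex set $\{0,\dots,L\}\times\{0,\dots,2X\}^3$. The vertex $(i-1,\bx)$ has edges to $(i,\bx)$ and, if it exists, to $(i,\bx+\bc_i)$. Thus $n=\Theta(LX^3)=\Theta(J^3L^4)$ and $m=\Theta(n)$.

Choose $\bx\in[X]^3$ and $(\theta_1,\theta_2)\in(0,1)^2$ uniformly and independently. We may assume that $\theta_1,\theta_2$ are irrational. The \emph{critical path} starts at $(0,\bx)$, and adds $\bc_i$ at step $i$ exactly when $\langle\bc_i,(\theta_1,\theta_2,-1)\rangle>0$. It stays in $G$ by \ref{S:sum}. None of these inner products is zero, so its choices uniquely maximize the inner product of the total displacement with $(\theta_1,\theta_2,-1)$. Hence the critical path, and each of its subpaths, is the only path between its endpoints.

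\paragraph{Typical directions.}
The fractions with denominator at most $2^j$ cut $[0,1]$ into intervals. Let $I_j(\theta)$ be the interval containing $\theta$. Put $A:=128J$, and call $(\theta_1,\theta_2)$ \emph{typical} if $I_j(\theta_1)$ and $I_j(\theta_2)$ have length at most $A/4^j$ for all $0\le j<J$.

\begin{claim}\label{cla:typical}
The direction is typical with probability at least $3/4$.
\end{claim}
\begin{proof}
Let $M:=2^j$. We use the classical facts that neighboring Farey fractions of order $M$, with reduced denominators $q\le q'$, differ by $1/(qq')$ and satisfy $q+q'>M$. Their interval thus has length less than $2/(qM)$. If it is longer than $A/M^2$, then $q<2M/A$. At most $2q$ fractions have denominator $q$, and each borders at most two intervals. So the long intervals have total length at most
\[
\sum_{q<2M/A}4q\cdot\frac{2}{qM}\le\frac{16}{A}.
\]
A union bound over $J$ scales and two coordinates proves the claim.
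\end{proof}

The \emph{span} of a pair of vertices is the difference of their layers.

\begin{claim}\label{cla:span}
Let $(u,v)$ have span $g\ge8$. The probability that the direction is typical and the critical path contains $u$ and $v$ is $O(J^2g^{-4/3}X^{-3})$.
\end{claim}
\begin{proof}
Choose $j$ with $8^{j+1}\le g<8^{j+2}$. By uniqueness, all critical paths through $u$ and $v$ agree between these vertices. By \ref{S:window}, this subpath determines how $\theta_1$ and $\theta_2$ compare with every fraction of denominator at most $2^j$. It therefore determines the rectangle $I_j(\theta_1)\times I_j(\theta_2)$. If this rectangle contains a typical direction, its area is at most $A^2/16^j=O(J^2g^{-4/3})$. For each direction, at most one of the $X^3$ starting points leads to $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcut}]
Let $H$ be a set of at most $\kappa n$ shortcuts. Call a shortcut \emph{long} if its span is at least $g_0:=(c\kappa J^2)^3$, where $c$ is a large constant. If the direction is typical, let $Y$ be the total span of the long shortcuts with both ends on the critical path. Otherwise let $Y:=0$. By Claim~\ref{cla:span},
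\[
\mathbb E\,Y\le\kappa n\cdot O\bigl(J^2g_0^{-1/3}X^{-3}\bigr)=O(L/c),
\]
which is at most $L/4$ for large $c$. By Claim~\ref{cla:typical}, some critical path $P$ with a typical direction has $Y\le L/3$.

Since $P$ is unique, every path in $G\cup H$ between its endpoints uses only vertices of $P$. Such a path crosses at least $2L/3$ layers using edges of span less than $g_0$. The diameter is therefore at least $2L/(3g_0)=\Omega\bigl(n^{1/4}/(\kappa^3\log^7n)\bigr)$.
\end{proof}

\subsection{Certified Shortcut Sets}

A certified shortcut must be assembled from shorter ones. It is therefore enough to make the graph hard at one small scale. We do this with the obstacle product of Abboud and Bodwin \cite{AB17}, and then apply the counting argument of \cite{HRZ26}.

We use the following standard graphs, which go back to Hesse \cite{Hes03}; see \cite[Section 2.3]{BFH26} for a construction with these parameters. For every $k\ge2$, there is a layered DAG $I$ with paths $P_1,\dots,P_Q$ from its first layer to its last such that:
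\begin{itemize}
\item $Q=k^{O(1)}$ and $|V(I)|+|E(I)|=O(Q)$;
\item each $P_a$ has $k$ edges and is the only path between its endpoints;
\item any two of the paths share at most one edge.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:certified}]
Let $L\ge2$ and $Z:=LQ^2$. Place a copy of $I$ at each point $(i,\bx)\in[L]\times[2Z]^2$. For each $a\in[Q]$, add an \emph{outer} edge labeled $a$ from the end of $P_a$ in copy $(i,\bx)$ to the start of $P_a$ in copy $(i+1,\bx+(a,a^2))$, whenever that copy exists. Both $n$ and $m$ are $O(LZ^2Q)=L^3k^{O(1)}$.

For each $\bx\in[Z]^2$ and $a\in[Q]$, define a critical path that starts in copy $(1,\bx)$ and alternates between copies of $P_a$ and outer edges labeled $a$. There are $Z^2Q$ critical paths, each with at least $Lk$ edges.

Each critical path is the only path between its endpoints. Indeed, the outer labels of any such path have mean $a$ and mean square $a^2$, so they all equal $a$. The uniqueness of $P_a$ then forces the remaining edges. Moreover, any two consecutive edges of a critical path determine $a$ and a visited copy, and hence determine the path. So a pair of vertices at distance at least two lies on at most one critical path.

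Let $H$ be a certified shortcut set that gives diameter at most $Lk/2$. Fix a critical path, and take a shortest path in $G\cup H$ between its endpoints. Repeatedly replace an edge not in $E$ by its two certifying edges. By uniqueness, all vertices stay on the critical path, and the process ends with the critical path itself. Each replacement adds one edge and removes a different shortcut. So at least $Lk/2$ edges of $H\setminus E$ have both ends on this path. Summing over the critical paths,
\[
|H|\ge Z^2Q\cdot Lk/2=\Omega(km).
\]

We may assume that $\eps$ is below a small absolute constant. Take $k:=\lceil L^{4\eps}\rceil$. Then $m^\eps\le L^{3\eps+O(\eps^2)}=o(k)$. For large $L$, a certified set with $O(m^{1+\eps})$ edges therefore leaves diameter greater than $Lk/2\ge n^{1/3-O(\eps)}$.
\end{proof}

\section*{AI Disclosure}
The proofs and text of this paper were produced by an AI model.

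\end{document}
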